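\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tq}{\tilde q}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Quantitative Well-Posedness for DNLS]{Quantitative Global Well-Posedness for the Derivative Nonlinear Schr\"odinger Equation with Arbitrary $L^2$ Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an explicit bound for the distance between two solutions of the derivative nonlinear Schr\"odinger (DNLS) equation in the critical space $L^2(\R)$, with no restriction on the mass or on the spectral data. It implies that on balls of $H^s(\R)$, $0<s<1/2$, the flow has modulus of continuity $(\log 1/\eps)^{-3s/(2-4s)}$ in the $L^2$ metric. Clusters of solitons show that this modulus is optimal.
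\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we determine how strongly solutions of the DNLS equation
\begin{equation}\label{DNLS1}
iu_t+u_{xx}+i(|u|^2u)_x=0,\qquad u(x,0)=u_0(x),\qquad x\in\R,
\end{equation}
depend on rough initial data. Jenkins, Liu, Perry and Sulem \cite{JLPS20} proved global well-posedness in $H^{2,2}(\R)=\{u\in H^2: x^2u\in L^2\}$, with locally Lipschitz dependence on the data and no spectral hypothesis. Harrop-Griffiths, Killip, Ntekoume and Vi\c{s}an \cite{HKNV} extended global well-posedness to $L^2(\R)$, but their continuity statement comes with no rate. We obtain a rate for all data in $L^2(\R)$, and show that it is best possible in every space $H^s(\R)$ with $0<s<1/2$.

As in \cite{JLPS20}, we set $q=u\exp(-i\int_x^\infty|u|^2)$ and work with
\begin{equation}\label{DNLS2}
iq_t+q_{xx}-iq^2\bar q_x+\tfrac12|q|^4q=0,\qquad q(x,0)=q_0(x).
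\end{equation}
Functions of bounded variation are multipliers on $H^s$ for $0\le s<1/2$, so this change of gauge is bi-Lipschitz on bounded subsets of these spaces. Schwartz data give global Schwartz solutions \cite{HO92,JLPS20}, and the mass $\|q\|_2^2$ is conserved. We measure the part of a function at frequencies above $N$ by
\[
\|f\|_{(N)}^2=\int_\R\min\{1,|k|/N\}\,|\hat f(k)|^2\,dk .
\]
This quantity decreases to $0$ as $N\to\infty$, while $N\|f\|_{(N)}^2$ is nondecreasing. Our main result is the following.

\begin{theorem}\label{thm:main}
For each $M>0$ there is $C=C(M)$ with the following property. Let $q,\tq$ be solutions of \eqref{DNLS2} whose data $q_0,\tq_0\in L^2(\R)$ have mass at most $M$. Let $N>0$ and $\delta=\|q_0\|_{(N)}+\|\tq_0\|_{(N)}$. Then for all $t\in\R$,
\begin{equation}\label{main}
\|q(t)-\tq(t)\|_2\le C\delta+C(1+|t|N^2)\exp\Big(C\big(|t|N^2\delta^4\big)^{1/3}\Big)\|q_0-\tq_0\|_2 .
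\end{equation}
\end{theorem}

Solutions with $L^2$ data are understood, as in \cite{HKNV}, as limits of Schwartz solutions. The existence of these limits follows from \eqref{main} for Schwartz solutions, so we also obtain a short new proof of the main theorem of \cite{HKNV}. The first term and the exponential in \eqref{main} are both sharp.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $c>0$ with the following property. Let $0<\delta\le c$, $N>0$, and suppose that $\lambda=(|t|N^2\delta^4)^{1/3}\ge1/c$. Then there are Schwartz solutions $q,\tq$ of \eqref{DNLS2} whose data both satisfy $\|f\|_2\le\delta$ and $\|f'\|_2\le3N\delta$, such that
\[
\|q_0-\tq_0\|_2\le\delta e^{-c\lambda},\qquad
\big\|\widehat{(q-\tq)}(\cdot,t)\big\|_{L^2(N\le|k|\le3N)}\ge c\delta .
\]
\end{theorem}

Together, these results identify the modulus of continuity of the flow.

\begin{theorem}\label{thm:modulus}
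Fix $0\le s'<s<1/2$ and $R_0>0$. Let $\Omega(\eps,t)$ be the supremum of $\|q(t)-\tq(t)\|_{H^{s'}}$ over all data with $\|q_0\|_{H^s},\|\tq_0\|_{H^s}\le R_0$ and $\|q_0-\tq_0\|_{H^{s'}}\le\eps$. For $0<\eps\le1/2$ and $|t|\ge1$,
\[
\Omega(\eps,t)\asymp\min\Big\{1,\ \frac{|t|}{\log^3(1/\eps)}\Big\}^{\frac{s-s'}{2-4s}},
\]
with constants that depend only on $s,s',R_0$. The lower bound persists if the data are required to be $\eps$-close in $H^s$. The same statements hold for \eqref{DNLS1}.
\end{theorem}

In particular, for $s<1/2$ the flow is not H\"older continuous from any ball of $H^s$ into $L^2$. By scaling, the dependence on $\eps$ is the same at every time $t\ne0$.

For $s\ge1/2$ the flow is locally Lipschitz in $H^s$ by the work of Takaoka \cite{T99}, and global by the work of Bahouri and Perelman \cite{BP}. For $s<1/2$ it is not uniformly continuous on balls of $H^s$ \cite{BL01}, and Lipschitz bounds in weaker norms fail on balls of $L^2$ \cite{HKNV}. Well-posedness in this range was obtained by the method of commuting flows, for $s\ge1/6$ in \cite{KNV,HKV} and for $s\ge0$ in \cite{HKNV}. To our knowledge, no modulus of continuity was known for any $s<1/2$.

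\begin{remark}
We do not claim that the factor $1+|t|N^2$ in \eqref{main} is optimal. It plays no role when $s<1/2$, but because of it \eqref{main} does not recover the known Lipschitz bound at $s=1/2$. The constant $C(M)$ is not effective, since we use the equicontinuity theorem of \cite{HKV}.
\end{remark}

\subsection{The Method: A Bounded Contour}

Let $\Psi,\tilde\Psi$ be the matrices of Jost solutions of the Kaup--Newell problem \cite{KN78} for $q,\tq$. We integrate an entry of $\tilde\Psi\Psi^{-1}$ around a closed contour of size $N$ in the spectral plane, against a weight that vanishes rapidly where the contour crosses the real axis. The result is a multiple of $\tq(t)-q(t)$, up to an error $O(\delta)$ in $L^2$. The same integral can be written as a linear expression in $\tq_0-q_0$ and $|\tq_0|^2-|q_0|^2$. Eigenvalues and spectral singularities inside the contour enter this expression only through the transfer matrix of the Lax pair, which is entire. We bound that matrix by subharmonicity, and the exponent $1/3$ comes from this step.

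Several ingredients are borrowed. Using solutions normalized at a finite point to bypass spectral singularities is the idea of Zhou \cite{Z89}, applied to DNLS in \cite{JLPS20} and put in terms of the transfer matrix by Bilman and Miller \cite{BM19}. Wronskian identities for a pair of potentials are classical \cite{CD76}. The trace formula is that of \cite{BP,HKV}, and the conservation argument of Section \ref{sec:tail} follows \cite{KS,KNV,BLP}. Our examples are relatives of the high-order solitons of \cite{BB19,BLM20}, in whose asymptotics the scale $t^{1/3}$ also appears.

\subsection{Plan of the Paper}

Section \ref{sec:direct} contains the estimates on the direct scattering problem, and Section \ref{sec:transfer} the bound on the transfer matrix. Theorem \ref{thm:main} is proved in Section \ref{sec:stab}, and Theorems \ref{thm:sharp} and \ref{thm:modulus} in Section \ref{sec:opt}. The trace formula is derived in Appendix \ref{app}.

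In Sections \ref{sec:direct}--\ref{sec:stab}, solutions are of Schwartz class with mass at most $M$, and constants depend only on $M$. We use two symmetries of \eqref{DNLS2}. The scaling $q\mapsto N^{-1/2}q(x/N,t/N^2)$ takes $\|\cdot\|_{(N)}$ to $\|\cdot\|_{(1)}$, and the reflection $q\mapsto\bar q(-x,-t)$ reverses time.

\section{The Direct Scattering Map}\label{sec:direct}

\subsection{Jost solutions and the transfer matrix}

Write $z=\zeta^2=\xi+iy$, and
\[
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\quad P=\tfrac i2|q|^2\sigma_3 .
\]
Equation \eqref{DNLS2} is the compatibility condition of $\psi_x=U\psi$ and $\psi_t=V\psi$, where
\[
U=-iz\sigma_3+\zeta Q+P,\qquad
V=2zU+i\zeta\sigma_3Q_x+\big(\tfrac i4|q|^4+\tfrac12(q\bar q_x-\bar qq_x)\big)\sigma_3 .
\]
For space-time points $p,p'$, the \emph{transfer matrix} $T(p,p')$ is the matrix solution in $p$ that equals $I$ at $p'$. It is entire in $\zeta$, has determinant $1$, and obeys
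\begin{equation}\label{sym}
X(-\zeta)=\sigma_3X(\zeta)\sigma_3,\qquad X(\bar\zeta)=J\overline{X(\zeta)}J^{-1}.
\end{equation}
Hence $\log\|T\|$ is a subharmonic function of $z\in\C$, even in $y$. If $X$ is entire and obeys \eqref{sym}, then $\zeta^{-1}X_{12}$ is an entire function of $z$.

We recall some standard facts \cite{KN78,LPS16,PS18}. Let $y\ge0$, with $\zeta$ in the first quadrant, and put $\theta=zx+2z^2t$. The Lax pair has solutions $\psi_-=e^{-i\theta}m$ and $\psi_+=e^{i\theta}n$ with $m\to e_1$ as $x\to-\infty$ and $n\to e_2$ as $x\to+\infty$. The function
\[
a(z)=\det(m,n)=\lim_{x\to+\infty}m_1
\]
is independent of $(x,t)$. The functions $a$, $m_1$, $n_2$, $\zeta^{-1}m_2$, $\zeta^{-1}n_1$ are analytic in $z\in\C^+$, and bounded and continuous on the closure. As $z\to\infty$,
\begin{equation}\label{asy}
\begin{gathered}
a,\,m_1,\,n_2=1+O(|z|^{-1}),\\
\zeta^{-1}m_2=\frac{\bar q}{2iz}+O(|z|^{-2}),\qquad\zeta^{-1}n_1=\frac{q}{2iz}+O(|z|^{-2}).
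\end{gathered}
\end{equation}
For real $z$,
\begin{equation}\label{real}
|m_1|^2+\sgn(z)|m_2|^2=1 .
\end{equation}
Scaling takes $z$ to $z/N$. Reflection preserves $a$ and exchanges $(m_1,m_2)$ with $(n_2,n_1)$, so each statement about $m$ has a counterpart for $n$.

For $y<0$ we define $\psi_\pm(\bar\zeta)=J\overline{\psi_\pm(\zeta)}$. Let $\Psi=(\psi_-,\psi_+)$, and where $a\ne0$ let $\Pi_\pm$ be the projection onto $\psi_\pm$ along $\psi_\mp$. For $p=(x,t)$ and $p'=(x',0)$ with $t>0$, we abbreviate $T=T(p,p')$, $\Pi_\pm=\Pi_\pm(p')$, and
\[
\xi_0=\frac{x'-x}{4t},\qquad\phi=4t|y|(\xi-\xi_0).
\]
Since $T=\Psi(p)\Psi(p')^{-1}$, we have for $y>0$
\begin{equation}\label{TPi}
\begin{aligned}
\|T\Pi_-\|=\|\Pi_+T^{-1}\|&=e^{\phi}\,|m(p)|\,|n(p')|/|a|,\\
\|T\Pi_+\|=\|\Pi_-T^{-1}\|&=e^{-\phi}\,|n(p)|\,|m(p')|/|a| .
\end{aligned}
\end{equation}
These norms are even in $y$.

\subsection{Estimates in terms of the high-frequency tail}

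\begin{lemma}\label{lem:jost}
Fix the time, let $y>0$, and put $\delta_z=\|q\|_{(|z|)}$. There is $C_0=C_0(M)\ge1$ such that the following statements, and their counterparts for $n$, hold.
\begin{enumerate}
\item[(i)] $|m|^2\le\exp\big(M(\im\zeta)^2/y\big)$. In particular, $|m|^2\le e^{M/2}$ when $\xi\ge0$.
\item[(ii)] If $y\ge C_0|z|\delta_z^2$, then $\|m-e_1\|_\infty\le1/4$.
\item[(iii)] If $1/2\le|z|\le2$ and $C_0\delta_z^2\le1$, then
\[
\|m_1-1\|_\infty+\Big\|\zeta^{-1}m_2-\frac{\bar q}{2iz}\Big\|_2\le\delta_z\,e^{C/y}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Gronwall's inequality, since
\[
\partial_x|m|^2=2\re\big((\zeta-\bar\zeta)qm_2\bar m_1\big)-4y|m_2|^2\le\frac{(\im\zeta)^2}{y}|q|^2|m_1|^2 .
\]

For the rest, rescale so that $|z|=1$ and write $\delta=\delta_z$. In both cases $\delta^2\le1/C_0$. Split $q=q_<+q_>$, with Fourier supports in $|k|\le1$ and $|k|>1$. Then
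\[
\|q_>\|_2+\|q_<'\|_2\lesssim\delta,\qquad\|q_<\|_\infty\lesssim\delta^{1/2},\qquad\|q_<\|_3^3\lesssim\delta .
\]
The second bound follows by splitting $\int|\hat q_<|$ at $|k|=\delta$, and the third from $\|f\|_3^3\lesssim\|f\|_2^2\|f\|_{\dot H^{1/2}}$.

We use a truncated form of the reduction to a Zakharov--Shabat problem \cite{KN78,PS18}. Let $W=\sigma_3Q_</(2i\zeta)$, which is uniformly small for large $C_0$, and let $\mu=(I+W)^{-1}m$. As $iz[\sigma_3,W]=\zeta Q_<$, we find $\mu'=\operatorname{diag}(0,2iz)\mu+B\mu$, where
\begin{equation}\label{B}
(I+W)B=B_0+PW+D,\qquad B_0=\zeta Q_>-W',\qquad D=-\tfrac i2\sigma_3QQ_> .
\end{equation}
Here $B_0$ is off-diagonal, and $B-B_0=(I+W)^{-1}(D+PW-WB_0)$. Therefore
\[
\|B_0\|_2+\|B-B_0\|_1\lesssim\delta .
\]
Let $\mathcal Rf(x)=\int_{-\infty}^xe^{2iz(x-x')}f(x')\,dx'$. Then $\mu_2=\mathcal R(B\mu)_2$ and $\mu_1=1+\int_{-\infty}^x(B\mu)_1$. Young's inequality gives
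\[
\|\mu_2\|_2\lesssim\frac\delta y\|\mu\|_\infty,\qquad
\|\mu-e_1\|_\infty\lesssim\Big(\frac{\delta}{\sqrt y}+\frac{\delta^2}y\Big)\|\mu\|_\infty .
\]
If $y\ge C_0\delta^2$, the last factor $\|\mu\|_\infty$ can be absorbed, and (ii) follows. In general $\|\mu\|_\infty\lesssim e^{M/2y}$ by (i). Then (iii) follows from $m_1=\mu_1+q_<\mu_2/(2i\zeta)$ and $m_2=\mu_2+\bar q_<\mu_1/(2i\zeta)$.
\end{proof}

\subsection{Time evolution of the tail}\label{sec:tail}

We use the following theorem of Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV}: \emph{if a set of Schwartz data for \eqref{DNLS1} is bounded and equicontinuous in $L^2$, then so is the union of its orbits.} For a bounded set, equicontinuity means that $\|u\|_{(N)}\to0$ uniformly as $N\to\infty$. The theorem also holds for \eqref{DNLS2}, because
\[
\|q(\cdot+h)-q\|_2\le\|u(\cdot+h)-u\|_2+\|u\|_2\sup_x\int_x^{x+|h|}|u|^2,
\]
and the same holds with $u$ and $q$ exchanged. We need a linear version of it.

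\begin{proposition}\label{prop:tail}
For all $N>0$ and $t\in\R$, $\|q(t)\|_{(N)}\lesssim\|q_0\|_{(N)}$.
\end{proposition}

\begin{proof}
\emph{Step 1.} For each $\eps>0$ there is $c>0$ such that $\|q_0\|_{(1)}\le c$ implies $\sup_t\|q(t)\|_{(1)}\le\eps$. Otherwise there are solutions $q_j$ with $K_j=\|q_j(0)\|_{(1)}\to0$ and $\sup_t\|q_j(t)\|_{(1)}>\eps$. The mass of $q_j(0)$ in $|k|>K_j$ is at most $K_j$. After rescaling frequency $K_j$ to $1$, the data are therefore equicontinuous. The orbits are not, since their norms $\|\cdot\|_{(1/K_j)}$ exceed $\eps$ at some time. This contradicts \cite{HKV}.

\emph{Step 2.} Suppose that $\delta=\|q\|_{(1)}$ is small. Put $\beta^2=\int\min\{1,k^2\}|\hat q|^2$ and $\gamma=\|q_<\|_6^3$. We claim that, for the principal logarithm,
\begin{equation}\label{loga}
\Big|\im\log a(i)-\frac12\int\frac{k^2}{k^2+4}|\hat q|^2\,dk\Big|\lesssim\delta^{1/2}\beta^2+\beta\gamma+\gamma^2 .
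\end{equation}
Take $z=i$ in \eqref{B}, and let $b=|q_>|+|q_<'|$, so that $\|b\|_2\lesssim\beta\le\delta$. Since $W^2=-|q_<|^2/4z$, we have $(I+W)^{-1}=(I-W)/(1+|q_<|^2/4z)$. The off-diagonal and diagonal parts of $B$ are thus
\[
B_0+E\qquad\text{and}\qquad D-WB_0-\tfrac18|q_<|^2|q|^2\sigma_3+E',
\]
where $|E|\lesssim|q_<|^2b+|q_<|^3+|q_<||q_>|^2$ and $|E'|\lesssim|q_<|^3b+|q_<|^2|q_>|^2+|q_<|^6$. So $\|E\|_{L^1+L^2}\lesssim\gamma+\delta^{1/2}\beta$, and $\|E'\|_1$ is bounded by the right side of \eqref{loga}.

The ratio $v=\mu_2/\mu_1$ is bounded, and $v=\mathcal R[B_{21}+(B_{22}-B_{11})v-B_{12}v^2]$. In the norm of $L^2\cap L^\infty$ this gives $\|v-\mathcal RB_{0,21}\|\lesssim\gamma+\delta^{1/2}\beta+\delta\|v\|$. Hence
\[
\|v\|\lesssim\beta+\gamma,\qquad\|v-\mathcal RB_{0,21}\|\lesssim\gamma+\delta^{1/2}\beta .
\]
Now $\log a=\int\mu_1'/\mu_1=\int(B_{11}+B_{12}v)$. The term $\frac18|q_<|^2|q|^2$ is real, and Plancherel's theorem gives
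\[
\int\big((D-WB_0)_{11}+B_{0,12}\,\mathcal RB_{0,21}\big)dx=\frac i2\int\frac k{k+2z}|\hat q|^2\,dk .
\]
This proves \eqref{loga}.

\emph{Step 3.} By scaling, take $N=1$. Fix a small $\eps=\eps(M)$, and let $c$ be as in Step 1. We may assume $0<\|q_0\|_{(1)}\le c$, since otherwise the claim is trivial by conservation of mass. Put $K=\|q_0\|_{(1)}^2/c^2$. Then $\|q_0\|_{(K)}\le c$, so $\|q(t)\|_{(\kappa)}\le\eps$ for all $\kappa\ge K$ and all $t$.

Apply \eqref{loga} after rescaling frequency $\kappa$ to $1$. Then $\beta^2$ becomes $\beta_\kappa(t)^2=\int\min\{1,k^2/\kappa^2\}|\hat q(k,t)|^2dk$. Splitting at the original frequency $K$ and using $\|f\|_6^6\le\|f\|_2^4\|f'\|_2^2$, we get $\gamma^2\lesssim K^2/\kappa^2+\eps^4\beta_\kappa^2$. For small $\eps$, the error in \eqref{loga} is therefore at most $\beta_\kappa^2/20+CK^2/\kappa^2$, while the main term lies between $\beta_\kappa^2/10$ and $\beta_\kappa^2/2$. Since $a$ is conserved,
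\[
\beta_\kappa(t)^2\lesssim\beta_\kappa(0)^2+K^2/\kappa^2\qquad(\kappa\ge K).
\]
Integrate over $K\le\kappa\le1$, using
\[
\min\{1,|k|\}-K\le\int_K^1\min\{1,k^2/\kappa^2\}\,d\kappa\le2\min\{1,|k|\}.
\]
We obtain $\|q(t)\|_{(1)}^2\lesssim\|q_0\|_{(1)}^2+K\lesssim\|q_0\|_{(1)}^2$.
\end{proof}

Integrating the square of this bound against $N^{2s-1}dN$ recovers the bound of \cite{HKV}:
\begin{equation}\label{Hs}
\|q(t)\|_{H^s}\lesssim_{s,M}\|q_0\|_{H^s},\qquad0<s<1/2 .
\end{equation}

\subsection{Factorization of the scattering data}

Fix $(x,t)$. Let $f(z)$ be one of $m_1$, $n_2$, $a$, and let $M_f$ be the mass of $q(t)$ on $(-\infty,x)$, $(x,\infty)$, $\R$, respectively. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:trace}
Let $z_j$ be the zeros of $f$ in $\C^+$. There is a measure $\varrho$ on $\R$, equal to $\pi^{-1}\log|f|\,d\omega\ge0$ on $(-\infty,0]$ and nonpositive on $(0,\infty)$, such that
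\[
f(z)=\prod_j\frac{z-z_j}{z-\bar z_j}\,\exp\Big(\frac1i\int\frac{d\varrho(\omega)}{\omega-z}\Big),\qquad
\frac{M_f}2=2\sum_j\arg z_j+\int\frac{d|\varrho|(\omega)}{|\omega|}.
\]
\end{lemma}

For $y>0$ and $\im\omega>0$ let
\[
g(z,\omega)=\frac1{2\im\omega}\log\Big|\frac{z-\bar\omega}{z-\omega}\Big|=\frac1{4\im\omega}\log\Big(1+\frac{4y\im\omega}{|z-\omega|^2}\Big),
\]
and for real $\omega$ let $g(z,\omega)=y/|z-\omega|^2$. In both cases
\begin{equation}\label{g}
\frac y{|z-\bar\omega|^2}\le g(z,\omega)\le\frac y{|z-\omega|^2}.
\end{equation}
Lemma \ref{lem:trace} gives
\[
\log|f|=H_f-G_f,
\]
where $H_f$ and $G_f$ are \emph{potentials} $\int g(z,\omega)\,d\nu(\omega)$ of positive measures. For $H_f$ the measure is $\varrho|_{(-\infty,0)}$. For $G_f$ it is $-\varrho|_{(0,\infty)}$ together with a mass $2\im z_j$ at each $z_j$. Both measures satisfy $\int d\nu/|\omega|\le M_f/2$. With \eqref{g}, this gives
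\begin{equation}\label{far}
\nu\{|\omega|\le8\}\le4M_f,\qquad\int_{|\omega|>8}g(z,\omega)\,d\nu(\omega)\le M_f\quad\text{for }|z|\le4 .
\end{equation}
Finally, $\log|m|$ is subharmonic and bounded above. By \eqref{real} and the maximum principle,
\begin{equation}\label{mH}
\log|m|\le\log\sqrt2+H_{m_1},\qquad\log|n|\le\log\sqrt2+H_{n_2}.
\end{equation}

\section{Growth of the Transfer Matrix}\label{sec:transfer}

We extend $g$ and the potentials to $y<0$ as even functions of $y$. We write $\avg_{D(z,r)}$ for the mean over a disc.

\begin{lemma}\label{lem:avg}
For $y\ge0$, $r>0$ and $\im\omega\ge0$, with an absolute constant,
\[
\avg_{D(z,r)}g(\cdot,\omega)\lesssim\frac{\log(2+y/r)}{y+r}.
\]
\end{lemma}

\begin{proof}
The integral of $g(\cdot,\omega)$ over any horizontal line is at most $\pi$. So the mean is at most $2/r$, which settles the case $r\ge y/4$. Let $r<y/4$ and $z'\in D(z,r)$. If $\im\omega\le y/2$, then $g(z',\omega)\lesssim1/y$ by \eqref{g}. Otherwise $g(z',\omega)\le y^{-1}\log(1+3y/|z'-\omega|)$, whose mean is $O(y^{-1}\log(2+y/r))$.
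\end{proof}

\begin{proposition}\label{prop:T}
Suppose that $t>0$, that $\|q(0)\|_{(1)},\|q(t)\|_{(1)}\le\delta$, and that $0<32C_0\delta^2\le1$. If $|\xi_0|\le2$, then at all points $z=\xi_0+iy$ with $|y|\le2$,
\[
\log\|T\|\lesssim1+(t\delta^4)^{1/3}.
\]
\end{proposition}

\begin{proof}
Put $h=16C_0\delta^2\le1/2$. At both times, $|z|\delta_z^2\le\max\{1,|z|\}\delta^2$. So Lemma \ref{lem:jost}(ii) applies whenever $|z|\le8$ and $y\ge h/2$. Since $\phi=0$ on the line $\xi=\xi_0$, \eqref{TPi} gives $\|T\|\lesssim1$ for $h\le y\le2$. It remains to treat $0\le y\le h$.

Let $f$ be $a$, or one of $m_1,n_2$ evaluated at $p$ or $p'$. We first show that
\begin{equation}\label{heighth}
G_f(\xi+ih)+H_f(\xi+ih)\lesssim1\qquad(|\xi|\le2).
\end{equation}
At these points $|f-1|\le1/4$, so it suffices to bound one of the two terms. If $\xi\ge0$, then $g(\xi+ih,\omega)\le1/(2|\omega|)$ for $\omega<0$, and so $H_f\le M/4$. If $\xi<0$, the part of $G_f$ coming from $\re\omega\ge0$ is at most $G_f(ih)$, which we have just bounded. By Lemma \ref{lem:trace}, at most $M/2\pi$ zeros have $\re z_j<0$. Those with $|z_j|\le8$ have $\im z_j\le h/2$ and contribute at most $\log3$ each. The others are covered by \eqref{far}. This proves \eqref{heighth}.

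Let $\mathcal P$ be the sum of $G_a$ and the four potentials $H_{m_1},H_{n_2}$ at $p,p'$, and let $\nu$ be its measure. For $0<r\le h$ we claim that
\begin{equation}\label{avgP}
\avg_{D(\xi_0+iy,r)}\mathcal P\lesssim\frac h{y+r}\log(2+y/r).
\end{equation}
The region $|\omega|>8$ contributes $O(1)$ by \eqref{far}. On the rest of the support of $\nu$ we have $\im\omega\le h/2$. If $|\re\omega-\xi_0|>2h$, then $g(\cdot,\omega)\lesssim g(\xi_0+ih,\omega)$ on the disc by \eqref{g}, so this region contributes $O(1)$ by \eqref{heighth}. The remaining region has $\nu$-measure $O(h)$, by \eqref{g} and \eqref{heighth}. Lemma \ref{lem:avg} now gives \eqref{avgP}.

By \eqref{TPi} and \eqref{mH}, $\log\|T\|\le C+|\phi|+\mathcal P$ almost everywhere. As $\log\|T\|$ is subharmonic on all of $\C$, its value at $\xi_0+iy$ is at most
\[
C+4t(y+r)r+\frac{Ch}{y+r}\log(2+y/r).
\]
Put $\lambda=1+(th^2)^{1/3}$, $\rho=h/\lambda$ and $r=\rho^2/(y+\rho)$. Then $t(y+r)r\le t\rho^2\le\lambda$. Also $y+r\ge\max\{y,\rho\}$ and $y/r=(y/\rho)^2+y/\rho$, so the last term is $O(h/\rho)=O(\lambda)$.
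\end{proof}

\section{Stability of the Reconstructed Potential}\label{sec:stab}

In this section $q,\tq$ are two solutions, and a tilde marks objects built from $\tq$. We fix $t>0$ and assume that $\|\cdot\|_{(1)}\le\delta$ for both solutions at times $0$ and $t$, where $0<32C_0\delta^2\le1$.

\subsection{Choice of the contour}

\begin{lemma}\label{lem:contour}
There is $R\in[1,2]$ such that $|a|,|\tilde a|\ge e^{-C/y}$ on the part $y>0$ of the square $\Gamma=\{|\xi|+|y|=R\}$.
\end{lemma}

\begin{proof}
Consider the discs $D(z_j,c\im z_j)$ around the zeros of $a$ and $\tilde a$ with $|z_j|\le8$. By \eqref{far}, their radii sum to at most $4cM$. For small $c=c(M)$, some $R\in[1,2]$ gives a square that misses all of them. For $z\in\Gamma$ and $\omega$ real or equal to one of these zeros, we then have $|z-\omega|\gtrsim y$, and so $g(z,\omega)\lesssim1/y$. Now \eqref{far} gives $G_a,G_{\tilde a}\lesssim1/y$.
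\end{proof}

We orient $\Gamma$ counterclockwise. By Lemmas \ref{lem:jost} and \ref{lem:contour}, on the upper half of $\Gamma$ and at times $0$ and $t$,
\begin{equation}\label{crude}
\|m\|_\infty+\|n\|_\infty+\|m_2\|_2+\|n_1\|_2+|a|^{-1}\le e^{C/y},
\end{equation}
and likewise for $\tq$. To offset this growth we use the weight
\[
w(z)=\exp\Big(-\frac A{R-z}-\frac A{R+z}\Big).
\]
It is analytic inside $\Gamma$ and continuous up to $\Gamma$. It satisfies $|w|\le1$ inside $\Gamma$ and $|w|\le e^{-A/2|y|}$ on $\Gamma$. The constants in the factors $e^{C/|y|}$ below do not depend on $A$. We fix $A=A(M)$ so large that $|w|e^{C/|y|}\le e^{-1/|y|}$ on $\Gamma$ for all of them.

Let $Z=\tilde\Psi\Psi^{-1}$, evaluated at $p=(x,t)$, and define
\[
F(x)=\oint_\Gamma w\,\zeta^{-1}Z_{12}\,dz .
\]
The matrices used in this section obey the second symmetry in \eqref{sym}, so that $X_{12}(\bar\zeta)=-\overline{X_{21}(\zeta)}$. To estimate a $(1,2)$ entry on $\Gamma$, it is thus enough to estimate both off-diagonal entries for $y>0$.

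\begin{lemma}\label{lem:recon}
$\big\|F-\pi w(0)\big(\tq(t)-q(t)\big)\big\|_2\lesssim\delta$.
\end{lemma}

\begin{proof}
For $y>0$ we have $Z_{12}=(\tilde n_1m_1-\tilde m_1n_1)/a$ and $Z_{21}=(\tilde m_2n_2-\tilde n_2m_2)/a$. By Lemma \ref{lem:jost}(iii) and \eqref{crude}, the factors $m_1,\tilde m_1,n_2,\tilde n_2,1/a$ differ from $1$ by at most $\delta e^{C/y}$. The same lemma approximates the other factors in $L^2$. Therefore, on all of $\Gamma$,
\[
\Big\|\zeta^{-1}Z_{12}-\frac{\tq(t)-q(t)}{2iz}\Big\|_{L^2_x}\le\delta e^{C/|y|}.
\]
Multiply by $w$, integrate, and use $\oint_\Gamma w\,dz/(2iz)=\pi w(0)$.
\end{proof}

\subsection{Representation in terms of the initial data}

Put $d=\tq_0-q_0$ and $e=|\tq_0|^2-|q_0|^2$, so that $\|e\|_1\lesssim\|d\|_2$. At $p'=(x',0)$, let
\[
\Delta=\tilde U-U=\begin{pmatrix}ie/2&\zeta d\\-\zeta\bar d&-ie/2\end{pmatrix}.
\]
For $\alpha,\beta\in\{+,-\}$ define the following functions of $(x,x',z)$:
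\[
K_{\alpha\beta}=\zeta^{-1}\big[\tilde T\tilde\Pi_\alpha\Delta\Pi_\beta T^{-1}\big]_{12},\qquad
K=\sum_{\alpha,\beta}K_{\alpha\beta}=\zeta^{-1}\big[\tilde T\Delta T^{-1}\big]_{12}.
\]
The function $K$ is entire in $z$. By \eqref{TPi} and \eqref{crude}, on $\Gamma$,
\begin{equation}\label{osc}
|K_{+-}|e^{2\phi}+|K_{-+}|e^{-2\phi}+|K_{--}|+|K_{++}|\le e^{C/|y|}\big(|d(x')|+|e(x')|\big).
\end{equation}
Let $\Gamma_L$ and $\Gamma_R$ be the parts of $\Gamma$ with $\xi<\xi_0$ and $\xi>\xi_0$. Let $S$ be the part of the line $\xi=\xi_0$ inside $\Gamma$, oriented downwards. It is empty unless $|x-x'|<8t$.

\begin{lemma}\label{lem:rep}
For every $x$,
\[
F(x)=\int_\R\Big(\int_{\Gamma_R}w(K_{--}+K_{+-})\,dz-\int_{\Gamma_L}w(K_{++}+K_{-+})\,dz+\int_SwK\,dz\Big)dx'.
\]
\end{lemma}

\begin{proof}
We have $\partial_{x'}[\tilde T\psi_\pm(p')]=-\tilde T\Delta\psi_\pm(p')$. Moreover,
\[
\tilde T\psi_\pm(p')-\tilde\psi_\pm(p)=\tilde T(\psi_\pm-\tilde\psi_\pm)(p')\to0\qquad\text{as }x'\to\pm\infty,
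\]
because $\|\tilde T\|=O(e^{|yx'|})$ and $(\psi_\pm-\tilde\psi_\pm)(p')=o(e^{-|yx'|})$ there. Integrate over the two half-lines and multiply on the right by $\Psi(p)^{-1}$. With $p_0=(0,0)$, this gives
\[
Z=\tilde T(p,p_0)T(p,p_0)^{-1}+\int_{-\infty}^0\tilde T\Delta\Pi_-T^{-1}dx'-\int_0^\infty\tilde T\Delta\Pi_+T^{-1}dx' .
\]
The first term is entire and does not contribute to $F$. By \eqref{osc}, we may exchange the integrals in $z$ and $x'$. Since $\oint_\Gamma wK\,dz=0$, both half-lines give the same integrand:
\[
F(x)=\int_\R\oint_\Gamma w(K_{--}+K_{+-})\,dz\,dx'.
\]
On $\Gamma_L$, write $K_{--}+K_{+-}=K-K_{++}-K_{-+}$. By Cauchy's theorem, the integral of $wK$ over $\Gamma_L$ equals its integral over $S$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first treat Schwartz solutions. By scaling and reflection, take $N=1$ and $t>0$. By Proposition \ref{prop:tail}, after multiplying $\delta$ by a constant we may assume that it bounds $\|\cdot\|_{(1)}$ for both solutions at all times. If $\delta=0$ or $32C_0\delta^2>1$, then \eqref{main} follows from conservation of mass. Otherwise the assumptions of this section hold. We estimate the three kinds of terms in Lemma \ref{lem:rep} in $L^2_x$.

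\emph{The terms $K_{+-}$ and $K_{-+}$.} We have $\phi\ge0$ on $\Gamma_R$ and $\phi\le0$ on $\Gamma_L$. By \eqref{osc}, these terms are bounded by
\[
\int_\Gamma e^{-1/|y|}\int_\R e^{-2|y|\,|x-x'+4t\xi|}\big(|d|+|e|\big)(x')\,dx'\,|dz| .
\]
By Young's inequality, the inner integral has $L^2_x$ norm at most $|y|^{-1}\|d\|_2+|y|^{-1/2}\|e\|_1$. The total is $O(\|d\|_2)$.

\emph{The terms $K_{--}$ and $K_{++}$.} For $y>0$, the off-diagonal entries of the matrix $\tilde T\tilde\Pi_-\Delta\Pi_-T^{-1}$ are, up to sign,
\[
\frac{\det(\Delta m,\tilde n)(p')}{a\tilde a}\,(\tilde m_jn_j)(p),\qquad j=1,2 .
\]
By \eqref{crude}, $\|\tilde m_jn_j\|_2\le e^{C/y}$. Also
\[
|\det(\Delta m,\tilde n)|\lesssim|e|\,|m|\,|\tilde n|+|d|\big(|m_2|\,|\tilde n|+|m|\,|\tilde n_1|\big),
\]
which has $L^1$ norm at most $e^{C/y}\|d\|_2$. The term $K_{++}$ has the same form, with $m$ and $n$ exchanged. We bound the integrals over $\Gamma_L$ and $\Gamma_R$ by the integrals of the absolute values over $\Gamma$. The total is again $O(\|d\|_2)$.

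\emph{The segment $S$.} Here $|\zeta|^{-1}\le|y|^{-1/2}$ and $\|T^{-1}\|=\|T\|$. Proposition \ref{prop:T}, applied to both solutions, gives
\[
\Big|\int_SwK\,dz\Big|\lesssim\exp\big(C(t\delta^4)^{1/3}\big)\,\mathbf 1_{|x-x'|<8t}\,\big(|d|+|e|\big)(x').
\]
By Young's inequality, this contributes at most $C(1+t)\exp(C(t\delta^4)^{1/3})\|d\|_2$.

Since $w(0)=e^{-2A/R}\gtrsim1$, these bounds and Lemma \ref{lem:recon} prove \eqref{main} for Schwartz solutions.

Now let $q_j$ be Schwartz solutions whose data converge in $L^2$. For each $N$ and $t_0$, \eqref{main} gives
\[
\limsup_{j,l\to\infty}\ \sup_{|t|\le t_0}\|q_j(t)-q_l(t)\|_2\lesssim\sup_j\|q_j(0)\|_{(N)},
\]
and the right side tends to $0$ as $N\to\infty$. So $q_j$ converges in $C([-t_0,t_0];L^2)$, to a limit that depends only on the limiting datum. Both \eqref{main} and \eqref{Hs} pass to the limit. \qed

\section{Optimality of the Estimate}\label{sec:opt}

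\subsection{Clusters of solitons}

Constants in this subsection are absolute. For any distinct $z_1,\dots,z_\ell\in\C^+$ and any nonzero norming constants, there is a potential with these discrete data and zero reflection coefficient \cite{JLPS18}. It generates the classical $\ell$-soliton solution, which is of Schwartz class, and $a=\prod(z-z_j)/(z-\bar z_j)$. The matrix $\mathbf M=(m,n/a)$ has determinant $1$ and extends to a rational function of $\zeta$ that obeys \eqref{sym}. Its second column has poles only at $z=z_j$, and its first column only at $z=\bar z_j$. We choose the norming constants so that $\psi_-=\psi_+$ at each $z_j$, that is,
\begin{equation}\label{norming}
m(z_j)=e^{2i\theta(z_j)}n(z_j).
\end{equation}
Reflection preserves all of these properties.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By the symmetries, take $N=1$ and $t>0$. Put
\[
\ell=\lfloor\lambda/40\rfloor,\qquad\eta=\frac{\delta^2}{5\ell},\qquad r=\frac\eta{100},\qquad z_*=1+i\eta .
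\]
Then $\ell$ is large, $\eta$ is small, and $t\eta^2=\lambda^3/(25\ell^2)\ge2000\,\ell$. Let $q$ and $\tq$ be the $\ell$-soliton solutions satisfying \eqref{norming} with eigenvalues
\[
z_j=z_*+\tfrac r{10}e^{2\pi ij/\ell},\qquad\tilde z_j=z_*+re^{2\pi ij/\ell},
\]
respectively. Let $\gamma$ be the circle $|z-z_*|=\eta/2$.

\emph{Step 1: size and frequency.} By Lemma \ref{lem:trace}, $\|q\|_2^2=4\sum\arg z_j\le\delta^2$. In particular, Lemma \ref{lem:jost}(i) gives $|m|,|n|\lesssim1$ on and inside $\gamma$. The coefficients of $z^{-1}$ and $z^{-2}$ in the expansion of $\log a$ give the standard identities
\[
\int k|\hat q|^2-\tfrac12\|q\|_4^4=-8\sum\im z_j,\qquad
\|q_x\|_2^2-\tfrac12\im\int|q|^2\bar qq_x=8\sum\im z_j^2 .
\]
Since $\|q\|_6^3\le\|q\|_2^2\|q_x\|_2$ and the mass is small, the second identity gives $\|q_x\|_2\lesssim\delta$. Both quartic terms are then $O(\delta^4)$. As $z_j=1+O(\eta)$, at all times
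\begin{equation}\label{freq}
\int(k+2)^2|\hat q|^2=\sum_j\big(8\im z_j^2-32\im z_j+16\arg z_j\big)+O(\delta^4)=O(\delta^4).
\end{equation}
Hence $\|q_x\|_2\le3\delta$. All of this also holds for $\tq$.

\emph{Step 2: the data are close.} Let $t=0$, $x\le0$ and $Y=\tilde{\mathbf M}\mathbf M^{-1}$. By \eqref{asy}, the rational function $\zeta^{-1}Y_{12}$ of $z$ behaves like $(\tq_0-q_0)/2iz$ at infinity. So $\pi(\tq_0-q_0)$ is its integral over $\gamma\cup\bar\gamma$.

By \eqref{norming}, the matrix $\mathbf N=(m,(n-e^{-2izx}m)/a)$ is analytic in $\C^+$. It has determinant $1$, and
\[
Y=\tilde{\mathbf N}\mathbf N^{-1}+e^{-2izx}\Big(\frac1{\tilde a}-\frac1a\Big)\,\tilde m\,(-m_2,\ m_1).
\]
The first term contributes nothing to integrals over $\gamma$. On $\gamma$ we have $|e^{-2izx}|\le e^{\eta x}$ and
\[
\Big|\frac1{\tilde a}-\frac1a\Big|=\frac{\big|(z-\bar z_*)^\ell-(z-z_*)^\ell\big|\,\big(r^\ell-(r/10)^\ell\big)}{\big|(z-z_*)^\ell-r^\ell\big|\,\big|(z-z_*)^\ell-(r/10)^\ell\big|}\lesssim\Big(\frac{10r}\eta\Big)^\ell=10^{-\ell}.
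\]
By \eqref{sym}, the integral over $\bar\gamma$ reduces to that of $\zeta^{-1}Y_{21}$ over $\gamma$. Hence $|\tq_0-q_0|\lesssim\eta10^{-\ell}e^{\eta x}$ for $x\le0$. Reflection gives the corresponding bound for $x\ge0$. Thus $\|\tq_0-q_0\|_2\lesssim\eta^{1/2}10^{-\ell}$, which is at most $\delta e^{-\ell}$ for large $\ell$.

\emph{Step 3: $q(t)$ is small on a half-line.} Put $x_1=-4t(1+r/2)$, so that
\[
\im\theta=y(x-x_1)+4ty(\xi-1-r/2).
\]
Let $\gamma'$ be the circle $|z-z_*|=r/4$. By \eqref{asy} and \eqref{norming},
\[
\pi q(x,t)=\oint_{\gamma'}\frac{n_1}{\zeta a}\,dz=\oint_{\gamma'}\frac{e^{-2i\theta}m_1}{\zeta a}\,dz .
\]
On $\gamma'$ we have $|1/a|\le2000^\ell$. For $x\le x_1$ we also have $|e^{-2i\theta}|\le e^{\eta(x-x_1)-t\eta r}$ there, and $t\eta r\ge20\ell$. Therefore
\begin{equation}\label{left1}
\|q(t)\|_{L^2(-\infty,x_1)}\lesssim\eta^{1/2}e^{-\ell}.
\end{equation}

\emph{Step 4: $\tq(t)$ has mass on that half-line.} Evaluate the Jost solutions of $\tq$ at $(x_1,t)$. Let $\mathcal J=\{j:\re\tilde z_j\ge1+0.8r\}$, so that $|\mathcal J|\ge\ell/10$, and let $b(z)=\prod_{j\in\mathcal J}(z-\tilde z_j)$. Let $\gamma''$ be the boundary of the rectangle $0.6r\le\xi-1\le2r$, $|y-\eta|\le r$. It encloses the zeros of $b$ and stays at distance at least $0.2r$ from them. On $\gamma''$ we have $|e^{2i\theta}|\le e^{-0.4t\eta r}\le e^{-8\ell}$.

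For $|z-z_*|=\eta/10$, Cauchy's formula and \eqref{norming} give
\[
\tilde m_1(z)=\frac1{2\pi i}\oint_\gamma\frac{b(z)}{b(z')}\frac{\tilde m_1(z')}{z'-z}\,dz'-\frac1{2\pi i}\oint_{\gamma''}\frac{b(z)}{b(z')}\frac{e^{2i\theta(z')}\tilde n_1(z')}{z'-z}\,dz'.
\]
The ratio $|b(z)/b(z')|$ is at most $4^{-|\mathcal J|}$ on $\gamma$ and at most $55^\ell$ on $\gamma''$. So $|\tilde m_1|\lesssim4^{-\ell/10}$ on this circle, and hence inside it. It follows that $G_{\tilde m_1}\gtrsim\ell$ on $D(z_*,\eta/10)$. On the other hand, by \eqref{far} and Lemma \ref{lem:avg}, the mean of $G_{\tilde m_1}$ over this disc is $O(M_{\tilde m_1}/\eta)$. Therefore
\begin{equation}\label{left2}
\|\tq(t)\|_{L^2(-\infty,x_1)}^2=M_{\tilde m_1}\gtrsim\ell\eta=\delta^2/5 .
\end{equation}

By \eqref{left1} and \eqref{left2}, $\|q(t)-\tq(t)\|_2\gtrsim\delta$. By \eqref{freq}, the frequencies $|k+2|>1$ contribute only $O(\delta^2)$ to this norm. The theorem follows.
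\end{proof}

\subsection{Proof of Theorem \ref{thm:modulus}}

Constants now depend on $s,s',R_0$. Put $L=\log(1/\eps)$.

\emph{Upper bound.} For $N\ge1$ we have $\delta\lesssim N^{-s}$ in Theorem \ref{thm:main}. Let $\Lambda=(|t|N^{2-4s})^{1/3}\ge1$. Since $|t|N^2\le\Lambda^{3/(1-2s)}$, \eqref{main} gives
\[
\|q(t)-\tq(t)\|_2\lesssim N^{-s}+e^{C\Lambda}\eps .
\]
Define $N$ by $2C\Lambda=L$. If this forces $N<1$, then $|t|/L^3\gtrsim1$, and we use conservation of mass instead. Otherwise $N\lesssim L^{3/(2-4s)}$, so that $e^{C\Lambda}\eps=e^{-L/2}\lesssim N^{-s}$. In both cases
\[
\|q(t)-\tq(t)\|_2\lesssim\min\{1,|t|/L^3\}^{s/(2-4s)}.
\]
Interpolation with \eqref{Hs} gives the bound in $H^{s'}$.

\emph{Lower bound.} Apply Theorem \ref{thm:sharp} with
\[
N=\max\{1,\ C_1L^3/|t|\}^{1/(2-4s)},\qquad\delta=c_1N^{-s},\qquad c_1=\min\{c,R_0/4,1/8\}.
\]
Then $\lambda\ge(c_1^4C_1)^{1/3}L$, and we choose $C_1$ so large that $c\lambda\ge2L$. In particular $\lambda\ge1/c$. By interpolation between $L^2$ and $H^1$, both data have $H^s$ norm at most $4N^s\delta\le R_0$, and
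\[
\|q_0-\tq_0\|_{H^s}\le8N^s\delta e^{-(1-s)c\lambda}\le\eps .
\]
At time $t$ we have $\|q(t)-\tq(t)\|_{H^{s'}}\ge cN^{s'}\delta\gtrsim N^{s'-s}$, which is the required bound.

The statements for \eqref{DNLS1} follow because the change of gauge fixes $0$ and is bi-Lipschitz on bounded subsets of $H^s$ and $H^{s'}$. \qed

\appendix

\section{The Trace Formula}\label{app}

We prove Lemma \ref{lem:trace}. For $f=a$ it is the trace formula of \cite{BP,HKV}. The following argument also covers $m_1$ and $n_2$.

The function $f$ is bounded and analytic in $\C^+$, continuous on the closure, and equal to $1+O(|z|^{-1})$ at infinity. The Volterra series for the Jost solutions gives $f(z)=e^{iM_f/2}+O(|z|)$ near $0$. By \eqref{real}, $|f|\le1$ on $(0,\infty)$ and $|f|\ge1$ on $(-\infty,0)$. So the zeros $z_j$ form a bounded set. Their accumulation points, and the support of the singular measure of $f$, lie in a compact subset of $(0,\infty)$. The canonical factorization \cite[Chapter II]{G07} now gives the product formula, where $\varrho$ is $\pi^{-1}\log|f|\,d\omega$ minus the singular measure. There is no further factor, because $f(iy)\to1$ as $y\to\infty$.

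We compute in two ways the increment of $\arg f$ along the real axis from $-\infty$ to $0$. First, it equals $M_f/2$ modulo $2\pi$. Replace $q$ by $\tau q$ with $0\le\tau\le1$. Since $|f|\ge1$ on the path for every $\tau$, the increment is continuous in $\tau$. It vanishes at $\tau=0$, so it equals $M_f/2$ exactly.

Second, the $j$th Blaschke factor contributes $2\arg z_j$. The exponent $\frac1i\int d\varrho/(\omega-z)$ is a logarithm of a function that is continuous and nonzero near $[-\infty,0]$ in the closed half-plane. It therefore extends continuously to this ray, and its values at the ends may be computed along the imaginary axis. By dominated convergence they are $0$ at infinity and
\[
\frac1i\int\frac{d\varrho}\omega=i\int\frac{d|\varrho|}{|\omega|}
\]
at the origin. Equating the two values of the increment proves the lemma. \qed

\end{document}
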